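# A Chvátal–Erdős theorem for digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every digraph with independence number at most $a$ and strong connectivity at least $2\cdot10^8a^2$ has a directed Hamilton cycle. Independence is measured in the underlying graph, so the theorem applies to oriented graphs. Whether any function of $a$ suffices was an open question, discussed by Jackson and Ordaz in 1990 and restated by Kühn and Osthus. We also prove that highly connected digraphs of bounded independence number are $k$-linked. As an application to oriented discrepancy, every orientation of a Hamiltonian graph $G$ has a Hamilton cycle whose number of backward edges is bounded in terms of $\alpha(G)$ alone.

## 1. Introduction

Digraphs are finite and have no loops or parallel arcs; cycles of length two are allowed. Paths and cycles in digraphs are directed. We write $\alpha(D)$ for the largest size of a vertex set spanning no arc. A digraph is *$k$-strong* if it has more than $k$ vertices and remains strongly connected whenever fewer than $k$ vertices are deleted.

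Gishboliner, Krivelevich and Michaeli [7] asked how close to directed a Hamilton cycle can be made in an orientation of a graph. Two evident obstructions to a fully directed Hamilton cycle are large independent sets and small directed cuts. For undirected graphs, the Chvátal–Erdős theorem [3] says that connectivity at least $\alpha(G)$ forces a Hamilton cycle, provided $|V(G)|\ge3$. For digraphs even the qualitative version was unknown.

**Question** (Jackson and Ordaz [10]; Kühn and Osthus [12, Question 9]). Is there a function $f_0$ such that every $f_0(a)$-strong digraph $D$ with $\alpha(D)\le a$ has a Hamilton cycle?

**Previous results.** The case $a=1$ is Camion's theorem [1]. For $a=2$, Chen and Manalastas [2] showed that strong connectivity gives a Hamilton path. The question is recorded as open in the 2026 paper [20], and I know of no earlier answer for any $a\ge2$.

More is known for the larger parameter $\alpha_2(D)$, the largest size of a set spanning no 2-cycle. Jackson [9] proved that connectivity $2^a(a+2)!$ suffices when $\alpha_2(D)\le a$. This was recently improved to $12000a^2$ [18], and then to a bound within a polylogarithmic factor of $a$ [19]. These results say nothing about oriented graphs, where $\alpha_2$ equals the number of vertices.

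**New results.** We answer the question with a quadratic bound.

**Theorem 1.** *Every $(2\cdot10^8a^2)$-strong digraph $D$ with $\alpha(D)\le a$ has a Hamilton cycle.*

The constant is not optimised. The complete bipartite digraph with parts of sizes $a-1$ and $a$ shows that connectivity $a$ is necessary. We do not determine whether a linear bound suffices.

A digraph is *$k$-linked* if, for any distinct vertices $s_1,\dots,s_k,t_1,\dots,t_k$, it has disjoint paths from $s_i$ to $t_i$ for $i=1,\dots,k$. Thomassen proved that highly connected tournaments are $k$-linked [16], but that no amount of connectivity makes every digraph 2-linked [17]. Our method extends the positive result to bounded independence number.

**Theorem 2.** *For all $a,k$ there is $n_0$ such that every $(2\cdot10^8ka^2)$-strong digraph with $\alpha\le a$ and at least $n_0$ vertices is $k$-linked. In particular, sufficiently large connectivity in terms of $a$ and $k$ implies $k$-linkedness.*

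Finally, we return to oriented discrepancy. For a Hamiltonian graph $G$ on $n$ vertices, let $\beta(G)$ be the least integer such that, in every orientation of $G$, some Hamilton cycle of $G$ can be traversed with at most $\beta(G)$ backward edges. The oriented discrepancy defined in [7] is $n-2\beta(G)$. Freschi and Lo [4] proved the conjecture of [7] that $\beta(G)\le n-\delta(G)$ when $\delta(G)\ge n/2$. Gerke, Guo, Gutin, Hao, Veeranonchai and Yeo [6] proved that $\beta(G)\le5$ when $\alpha(G)\le2$. We determine exactly when $\beta$ is bounded.

**Corollary 3.** *There is a function $g$ such that $\alpha(G)\le\beta(G)\le g(\alpha(G))$ for every Hamiltonian graph $G$.*

**Method.** The Gallai–Milgram theorem partitions $D$ into at most $a$ paths. Joining these by Menger's theorem uses paths of uncontrolled length, which destroy the partition. Covering the remaining vertices again then produces new, uncontrolled endpoints.

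We break this circle with an absorber on $O(a^2)$ vertices. It is built from antidirected trees, which let us choose attachment points at the end of the argument, and from switches, which merge cycles. The absorber itself has to be closed up by long paths. We take these from fans fixed before a random choice, which lets us borrow vertices from them later.

Absorption was developed by Rödl, Ruciński and Szemerédi [15]. Dominating sets, linkages and Gallai–Milgram covers were combined for tournaments by Kühn, Lapinskas, Osthus and Patel [11] and by Pokrovskiy [14]. Lemma 5 is a capped variant of the fractional domination bound in [8].

## 2. Preliminaries

Throughout, $D$ is a digraph with vertex set $V$ and $\alpha(D)\le a$. A subdigraph is *connected* if its underlying graph is connected, and *components* are meant in this sense. In a $k$-strong digraph all in- and out-degrees are at least $k$, and deleting $j<k$ vertices leaves a $(k-j)$-strong digraph. We use Menger's theorem in its standard forms.

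For $x:V\to\mathbb R_{\ge0}$ write $x(S)=\sum_{v\in S}x(v)$. The Motzkin–Straus theorem [13] states that a graph $G$ with $\alpha(G)\le a$ satisfies $\sum_vx(v)^2+2\sum_{uv\in E(G)}x(u)x(v)\ge x(V)^2/a$. Hence

$$\sum_{v}x(v)\bigl(x(v)+2x(N^+(v))\bigr)\ge x(V)^2/a. \tag{1}$$

Taking $x$ to be an indicator function shows that

$$\text{any $q$ vertices span at least }\tfrac q2\left(\tfrac qa-1\right)\text{ arcs.} \tag{2}$$

We need the following known form of the Gallai–Milgram theorem [5]. A single vertex counts as a path.

**Lemma 4.** *Let $\mathcal P$ be a family of disjoint paths. Its vertex set can be partitioned into at most $a$ paths, each starting at a first vertex of a path of $\mathcal P$ and ending at a last vertex of a path of $\mathcal P$.*

*Proof.* We show, by induction on the number of vertices, that a family of $k>a$ paths can be replaced in this way by exactly $k-1$ paths. There is an arc $xy$ between two last vertices. If $y$ is a path by itself, append it to $x$.

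Otherwise let $z$ precede $y$. Delete $y$ and apply induction. Exactly one last vertex is lost, so $z$ or $x$ is still last. Append $y$ to $z$ if $z$ is last, and to $x$ otherwise. ∎

**Lemma 5.** *For every $t\ge1$ there is $p:V\to[0,1]$ with $p(V)\le8at$ such that every $v$ with $p(v)<1$ satisfies $p(N^+(v))\ge t$ and $p(N^-(v))\ge t$.*

*Proof.* By Brouwer's fixed point theorem there is $x\in[0,1]^V$ with
$$x(v)=\min\bigl\{1,\max\{0,\;t+1-x(N^+(v))\}\bigr\}\quad\text{for all }v.$$
If $x(v)<1$, then $x(N^+(v))>t$. If $x(v)>0$, then $x(v)+x(N^+(v))\le t+1$. Thus (1) gives $x(V)^2/a\le2(t+1)x(V)$, so $x(V)\le4at$. Construct $x'$ in the same way using in-neighbourhoods, and let $p=\max\{x,x'\}$. ∎

## 3. Switches and selectors

A *switch* consists of four distinct vertices $x,x',y,y'$ and the arcs $xy,xy',x'y,x'y'$. Its *tails* are $x,x'$ and its *heads* are $y,y'$. A *block* is a switch or a single arc.

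A *frame* is a subdigraph given as a union of blocks and isolated vertices, in which every vertex is a tail of at most one block and a head of at most one block. A frame has equally many tails and heads.

A *cycle factor* is a spanning subdigraph with all in- and out-degrees equal to one. It *respects* a frame if it contains every single-arc block and two disjoint arcs of every switch.

**Lemma 6.** *Suppose a cycle factor of $D$ respects a connected frame $\Phi$, and each of its cycles meets $\Phi$. Then $D$ is Hamiltonian.*

*Proof.* Take such a factor with the fewest cycles. Suppose its two arcs $xy,x'y'$ in some switch lie on different cycles. Replacing them by $xy',x'y$ merges these cycles and preserves the hypotheses, a contradiction. So the vertices of each block lie on one cycle. Since $\Phi$ is connected, all its vertices lie on one cycle, which must be the only cycle. ∎

**Lemma 7.** *Let $F\subseteq V$ and $q=5a$. Let $u_1,\dots,u_q\in F$ be distinct, each with at least $2q$ out-neighbours outside $F$. Then for some $i\ne j$ one of the following holds.*

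1. *There is a switch with tails $u_i,u_j$ and heads outside $F$.*
2. *There is a switch disjoint from $F$ with tails $x\in N^+(u_i)$ and $x'\in N^+(u_j)$.*

*The same holds with all directions reversed.*

*Proof.* Suppose the first outcome fails. Then any two of the $u_i$ have at most one common out-neighbour outside $F$. So we can choose pairwise disjoint sets $N_i\subseteq N^+(u_i)\setminus F$ of size $q$.

Call $(\{x,x'\},y)$ a *cherry* if $xy,x'y$ are arcs and $x,x',y$ lie in three different sets $N_i$. By (2), every transversal of $N_1,\dots,N_q$ spans at least $2q$ arcs. Since $\binom d2\ge d-1$, it contains at least $q$ cherries.

There are $q^q$ transversals, and each cherry lies in $q^{q-3}$ of them. Hence there are at least $q^4$ cherries. There are fewer than $q^4$ pairs $\{x,x'\}$, so two cherries have the same pair. They form the required switch. ∎

An *out-selector* is an oriented tree in $D$ whose vertices are divided into *nodes* and *links*, such that every arc goes from a node to a link and every link has degree two. An *in-selector* is defined in the same way, with arcs going from links to nodes. Selectors have the following property:

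$$\text{deleting any one node from a selector leaves a graph with a perfect matching.} \tag{3}$$

To see this, root the tree at that node and match each link with its child.

**Lemma 8.** *Let $b\ge a$, let $D$ be $200ab$-strong, and let $X\subseteq V$ with $1\le|X|\le b$. Then $D$ has an out-selector on at most $40b$ vertices whose nodes include $X$. The same holds for in-selectors.*

*Proof.* A *zigzag* of length $2\ell\ge2$ is a sequence of distinct vertices
$$v_0\to y_1\leftarrow v_1\to\cdots\to y_\ell\leftarrow v_\ell .$$
Call it *short* if its length is at most four.

*Choosing centres.* Take a maximal sequence of distinct vertices $c_1,\dots,c_r$ with the following property. For each $i$, some set $Z_i$ of at most $50b$ vertices meets the interior of every short zigzag from $c_i$ to $\{c_1,\dots,c_{i-1}\}$.

We claim that $r\le3a$. Otherwise choose distinct $y_i\in N^+(c_i)$ for $i\le3a+1$, avoiding $c_1,\dots,c_{3a+1}$ and $Z_2\cup\dots\cup Z_{3a+1}$. The degree bound allows this. By (2), the $y_i$ span more than $3a+1$ arcs, so some $y_h$ has two out-neighbours $y_i,y_j$ with $i>j$. The zigzag $c_i\to y_i\leftarrow y_h\to y_j\leftarrow c_j$ contradicts the choice of $Z_i$.

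Let $C=\{c_1,\dots,c_r\}$. By maximality, every $v\notin C$ has a short zigzag to $C$ whose interior avoids any prescribed set of at most $50b$ vertices.

*Building the tree.* Start with the forest $T$ that has node set $X\cup C$ and no arcs. As long as possible, add a zigzag of length at most ten that joins nodes in different components and has its interior outside $T$. Every component remains an out-selector. There are fewer than $4b$ steps, each adding at most nine vertices, so $|V(T)|\le40b$. Suppose for a contradiction that the final $T$ is disconnected.

For $v\notin V(T)$, a *route* from $v$ is a short zigzag from $v$ to $C$ with interior outside $T$. There is a route from $v$ whose interior avoids any ten further prescribed vertices.

Two routes from $v$ with disjoint interiors end in the same component of $T$, since otherwise their union could be added to $T$. Given any two routes from $v$, there is a third whose interior avoids both of theirs. So all routes from $v$ end in the same component, which we call $\gamma(v)$.

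Let $D'=D-V(T)$. If distinct vertices $v,v'$ of $D'$ have a common out-neighbour $y$ in $D'$, then $\gamma(v)=\gamma(v')$. Otherwise we could extend $v\to y\leftarrow v'$ by routes from $v$ and $v'$ to a zigzag that can be added to $T$.

We deduce that $\gamma$ is constant. If not, $V(D')$ splits into nonempty sets $V_0,V_1$ such that no vertex of $D'$ has in-neighbours in both. Let $I$ be the set of vertices of $V_1$ with an in-neighbour in $V_0$. These have no in-neighbour in $V_1$, so $I$ is independent and $|I|\le a$. Now $D'-I$ is strongly connected but has no arc from $V_0$ to $V_1\setminus I$. Hence $V_1=I$. By symmetry $|V_0|\le a$ as well. This is impossible, because $D'$ is $160ab$-strong.

Finally, take a node $x$ in a component other than the constant value of $\gamma$. Choose $x\to y\leftarrow v$ with $y,v\notin V(T)$, and extend this by a route from $v$ avoiding $y$. The resulting zigzag can be added to $T$, a contradiction. ∎

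## 4. The absorber

From now on put
$$R=100a,\qquad m=3\cdot10^7a^2,\qquad K=2\cdot10^8a^2.$$
Note that $K\ge6m$.

**Proposition 9.** *Let $D$ be $2m$-strong. Let $X_1,\dots,X_R,Y_1,\dots,Y_R$ be pairwise disjoint, possibly empty, vertex sets of size at most $600a$. Then there are a set $A\subseteq V$ with $|A|\le m$, disjoint sets $U,W\subseteq A$ with $|U|=|W|$, and a set $J\subseteq[R]$ with $|J|\ge R-20a$, such that the following hold.*

**(i)** *$A$ is the vertex set of a connected frame $\Phi$. For $j\in J$, the set $X_j$ lies in $A\setminus U$ and contains no tail of $\Phi$, and $Y_j$ lies in $A\setminus W$ and contains no head of $\Phi$.*

**(ii)** *Suppose $V\setminus A$ is partitioned into paths $P_1,\dots,P_r$. Let $e_i$ be an in-neighbour of the first vertex of $P_i$, and let $f_i$ be an out-neighbour of its last vertex. Suppose that*

- *the $e_i$ are distinct and consist of all of $U$ and at most one vertex of each $X_j$, $j\in J$;*
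- *the $f_i$ are distinct and consist of all of $W$ and at most one vertex of each $Y_j$, $j\in J$.*

*Then $D$ is Hamiltonian.*

*Proof.* **Step 1: selectors.** Greedily choose $R^2$ disjoint arcs $x_{ij}y_{ij}$, for $i,j\in[R]$, avoiding all the given sets. Put $b=700a$. By Lemma 8, choose pairwise disjoint out-selectors $T_1,\dots,T_R$ and in-selectors $T'_1,\dots,T'_R$, each on at most $40b$ vertices, such that

- the nodes of $T_i$ include $X_i\cup\{x_{ij}:j\in[R]\}$;
- the nodes of $T'_j$ include $Y_j\cup\{y_{ij}:i\in[R]\}$.

In each application we first delete the earlier selectors and the vertices prescribed for later ones. This removes at most $80Rb$ vertices, so what remains is $200ab$-strong.

For nonempty $J\subseteq[R]$, let $H_J$ be the union of the selectors $T_j,T'_j$ with $j\in J$ and the arcs $x_{ij}y_{ij}$ with $i,j\in J$. Then $H_J$ is connected.

Call the nodes of out-selectors and the links of in-selectors *sources*, and call the other selector vertices *sinks*. Every arc of $H_J$ goes from a source to a sink. Each selector has one more node than it has links, so $H_J$ has equally many sources and sinks.

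We shall maintain a set $J$ and a frame $\Phi$ containing $V(H_J)$ such that

$$\text{no source of $H_J$ is a tail of $\Phi$, and no sink of $H_J$ is a head of $\Phi$.} \tag{4}$$

Initially $J=[R]$, and $\Phi$ consists of the vertices of $H_J$ with no arcs.

**Step 2: reducing to few components.** Call a vertex of $\Phi$ *out-free* if it is neither a source of $H_J$ nor a tail of $\Phi$. Call it *in-free* if it is neither a sink of $H_J$ nor a head of $\Phi$. Initially every component of $\Phi$ has an out-free or an in-free vertex, and this remains true during Step 2.

Suppose $\Phi$ has at least $10a$ components. Up to reversing directions, there are out-free vertices $u_1,\dots,u_{5a}$ in distinct components. Apply Lemma 7 with $F=V(\Phi)$. Add the resulting switch to $\Phi$ and, in the second outcome, also add the blocks $u_ix$ and $u_jx'$. The result is a frame satisfying (4). Two components have merged, at most four vertices were added, and the heads of the new switch are out-free.

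Repeat until there are fewer than $10a$ components. At all times $|V(\Phi)|\le5\cdot80Rb\le m$, so the degree hypothesis of Lemma 7 holds.

**Step 3: sacrificing selectors.** Suppose an arc $uv$ of $H_J$ joins two components of $\Phi$. Add it to $\Phi$ as a block; by (4), the result is a frame. Remove from $J$ the at most two indices whose selectors contain $u$ or $v$. This restores (4).

Repeat while possible. There are fewer than $10a$ repetitions, so $|J|\ge R-20a$ at the end. Since $H_J$ is connected, all its vertices now lie in one component of $\Phi$. Replace $\Phi$ by this component and put $A=V(\Phi)$.

Let $U$ and $W$ be the sets of out-free and in-free vertices for the final $\Phi$ and $J$. They are disjoint because $\Phi$ has no isolated vertex. There are equally many tails and heads, and equally many sources and sinks, so (4) gives $|U|=|W|$. Statement (i) follows from (4) and the definitions.

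**Step 4: proof of (ii).** Since $|U|=|W|$, equally many sets $X_i$ and $Y_j$ with indices in $J$ are unused. Pair the unused $X_i$ with the unused $Y_j$, and take the arc $x_{ij}y_{ij}$ for each pair.

Every out-selector of $H_J$ now has one distinguished node, which is either some $e_h$ or the tail of a chosen arc. Likewise every in-selector has one, which is either some $f_h$ or the head of a chosen arc. By (3), take a perfect matching of each selector minus its distinguished node.

To these arcs add the arcs of $e_hP_hf_h$ for all $h$, all single-arc blocks of $\Phi$, and two disjoint arcs from each switch of $\Phi$.

The set $V$ is the disjoint union of $V\setminus A$, $U$, the sources of $H_J$ and the tails of $\Phi$. A vertex of each kind has exactly one outgoing arc among those chosen. The same holds for incoming arcs by symmetry. We therefore have a cycle factor that respects $\Phi$. Each of its cycles meets $A$, so Lemma 6 applies. ∎

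## 5. Proof of Theorem 1

Let $D$ be $K$-strong with $\alpha(D)\le a$.

**Step 1: weights and fans.** Let $p$ be given by Lemma 5 with $t=8R$, and put $E=\{v:p(v)=1\}$. Then
$$|E|\le p(V)\le64aR\le m.$$

Apply Lemma 5 again with $t=K$. For each of the at most $8aK$ vertices that receive weight one, raise the weights of $K$ of its in-neighbours and $K$ of its out-neighbours to one. This gives $w:V\to[0,1]$ such that

$$w(V)\le24aK^2,\qquad w(N^+(v))\ge K,\qquad w(N^-(v))\ge K\quad\text{for every }v. \tag{5}$$

Fix a set $B$ of $K$ vertices. By Menger's theorem, each vertex $v$ has $K$ paths to the distinct vertices of $B$ that pairwise share only $v$. One of them is trivial if $v\in B$. There is a similar fan from $B$ to $v$. Fix two such fans for each $v$, and let $D_v$ be their union. Every vertex other than $v$ has at most four neighbours in $D_v$.

**Step 2: random attachment sets.** Independently for each vertex $v$, place $v$ in at most one of $X_1,\dots,X_R,Y_1,\dots,Y_R$, choosing each set with probability $p(v)/(2R)$.

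Call $v\notin E$ *attachable* if it has in-neighbours in at least $R/2$ of the sets $X_j$ and out-neighbours in at least $R/2$ of the sets $Y_j$. Call $v\notin E$ *bad* otherwise. Vertices of $E$ are neither attachable nor bad.

Fix $v\notin E$ and a family of $R/2$ of the sets $X_j$. The probability that none of them contains an in-neighbour of $v$ is
$$\prod_{u\in N^-(v)}\bigl(1-p(u)/4\bigr)\le e^{-2R}.$$
The same bound holds for out-neighbours and the $Y_j$. So every vertex is bad with probability at most $2\cdot2^Re^{-2R}\le e^{-R}$.

Let $S_v$ be the set of vertices other than $v$ that are adjacent in $D_v$ to a bad vertex. The fans were fixed in advance, so $\mathbb E\,w(S_v)\le4w(V)e^{-R}$.

Call $v$ *unsafe* if it is bad or $w(S_v)\ge1$, and *safe* otherwise. By Markov's inequality, $v$ is unsafe with probability at most $5w(V)e^{-R}$. The expected $w$-weight of the unsafe vertices is thus at most
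$$5w(V)^2e^{-R}\le 2880a^2K^4e^{-100a}<10^{37}a^{10}e^{-100a}<\tfrac12 .$$
The expected total size of the $2R$ sets is at most $64aR$. By Markov's inequality we can fix an outcome in which their total size is at most $128aR$ and

$$\text{the unsafe vertices have total $w$-weight less than one.} \tag{6}$$

The words attachable, bad and safe refer to this outcome from now on.

Fewer than $R/4$ of the sets have more than $600a$ vertices. Replace those by empty sets, and apply Proposition 9 to obtain $A,U,W,J$. Since $R/2-R/4-20a=5a$, we have the following.

> **(7)** Every attachable vertex has in-neighbours in at least $5a$ sets $X_j$ with $j\in J$, and out-neighbours in at least $5a$ sets $Y_j$ with $j\in J$.

**Step 3: closing up the absorber.** Choose a safe out-neighbour of each vertex of $U$ and a safe in-neighbour of each vertex of $W$, all distinct and outside $A\cup E$. This can be done greedily by (5) and (6), since the excluded vertices always have weight less than $3m+1$. Call the two resulting sets $U'$ and $W'$. Then $|U'\cup W'|\le m$. Put
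$$D^*=\Bigl(\bigcup_{v\in U'\cup W'}D_v\Bigr)-(A\cup E).$$

We claim that no set $Z$ with $|Z|<|U|$ meets every path from $U'$ to $W'$ in $D^*$. Choose $u\in U'\setminus Z$ and $v\in W'\setminus Z$. The set $Z\cup A\cup E$ contains neither $u$ nor $v$, and has fewer than $3m\le K/2$ vertices. It therefore meets fewer than half of the paths in the fan from $u$ to $B$, and fewer than half of those in the fan from $B$ to $v$. For some vertex of $B$ both paths survive, so $u$ reaches $v$ in $D^*-Z$. This proves the claim.

By Menger's theorem, $D^*$ contains a family $\mathcal Q$ of $|U|$ disjoint paths whose first vertices form $U'$ and whose last vertices form $W'$.

**Step 4: vertices that can be borrowed.** Call a vertex *good* if it is not bad and lies outside
$$A\cup E\cup U'\cup W'\cup\bigcup_{v\in U'\cup W'}S_v.$$
All vertices of $U'\cup W'$ are safe. Together with (6), this shows that the vertices that are not good have total weight at most $4m+1$. By (5) and $w\le1$, every vertex has at least $2a$ good in-neighbours and at least $2a$ good out-neighbours.

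Good vertices are attachable. Moreover, if a good vertex $y$ lies on a path of $\mathcal Q$, then it is an interior vertex and both its neighbours on that path are attachable. Indeed, such a neighbour lies outside $E$ and is adjacent to $y$ in some $D_v$ with $v\in U'\cup W'$. It is not bad, because $y\ne v$ and $y\notin S_v$.

**Step 5: covering the rest.** By Lemma 4, partition the non-attachable vertices outside $A\cup V(\mathcal Q)$ into at most $a$ paths. Extend each path by a good in-neighbour of its first vertex and a good out-neighbour of its last vertex, choosing all these vertices distinct.

Delete the at most $2a$ chosen vertices from the paths of $\mathcal Q$, where they occur. This leaves a family $\mathcal Q'$ of at most $|U|+2a$ paths. Every vertex of $U'$ is still a first vertex, and every vertex of $W'$ is still a last vertex. By Step 4, all other first and last vertices are attachable.

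Every vertex of $V\setminus A$ that is not yet covered is attachable. Regard these vertices as one-vertex paths, and apply Lemma 4 to them together with the extended paths. We obtain at most $a$ paths with attachable first and last vertices. Together with $\mathcal Q'$, they partition $V\setminus A$ into paths $P_1,\dots,P_r$ with $r\le|U|+3a$.

If $P_i$ starts in $U'$, let $e_i$ be the corresponding vertex of $U$. At most $3a$ paths remain, and their first vertices are attachable. By (7), we can greedily choose their vertices $e_i$ in distinct sets $X_j$ with $j\in J$. Choose the $f_i$ in the same way from $W$ and the sets $Y_j$. Proposition 9(ii) now gives a Hamilton cycle. ∎

## 6. Proof of Theorem 2

Let $D$ be $kK$-strong, and let $s_1,\dots,s_k,t_1,\dots,t_k$ be distinct vertices. If $|V|$ is large in terms of $a$ and $k$, Ramsey's theorem gives a transitive tournament on $2k$ other vertices as a subdigraph. So there are further distinct vertices $h_1,\dots,h_k,h'_1,\dots,h'_k$ with all arcs $h_ih'_j$ present.

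For each of the $2k$ pairs $(u,v)$ of the form $(s_i,h_i)$ or $(h'_i,t_i)$, we construct a frame as follows. Delete the $4k$ named vertices and all earlier frames. What remains is $2m$-strong. Apply Proposition 9 there, taking the $Y_j$ to be singletons in $N^+(u)$ and the $X_j$ to be singletons in $N^-(v)$. For one $j\in J$, add as blocks the arc from $u$ to $Y_j$ and the arc from $X_j$ to $v$. By (i), this gives a connected frame on at most $m+2$ vertices in which $u$ is only a tail and $v$ is only a head.

Let $\Psi$ be the union of these $2k$ disjoint frames. Among its vertices other than the $4k$ named ones, let $U_0$ be those that are not tails, and let $W_0$ be those that are not heads. These sets are disjoint and have equal size. By Menger's theorem there are $|U_0|$ disjoint paths from $U_0$ to $W_0$ with interiors outside $\Psi$. Add their arcs to $\Psi$ as blocks. Now every vertex of $\Psi$ other than the named ones is both a head and a tail.

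Form a directed multigraph $\Gamma$ whose vertices are the blocks of $\Psi$ and two new vertices $\sigma,\zeta$. Each vertex of $\Psi$ becomes an arc of $\Gamma$, going from the block in which it is a head to the block in which it is a tail. For the named vertices we supply the missing ends: $s_i$ starts at $\sigma$, $t_i$ ends at $\sigma$, $h_i$ ends at $\zeta$, and $h'_i$ starts at $\zeta$.

Every vertex of $\Gamma$ has equal in- and out-degree. The $2k$ original frames give $2k$ edge-disjoint undirected paths between $\sigma$ and $\zeta$. Hence every cut separating $\sigma$ and $\zeta$ has at least $k$ arcs in each direction, and there are $k$ arc-disjoint paths from $\sigma$ to $\zeta$. After their arcs are deleted, the only degree imbalances are $k$ at $\zeta$ and $-k$ at $\sigma$. So the remaining arcs contain $k$ arc-disjoint paths from $\zeta$ to $\sigma$.

Within a block, every tail sends an arc to every head. These $2k$ paths therefore correspond to vertex-disjoint paths of $D$, with $k$ from $\{s_i\}$ to $\{h_i\}$ and $k$ from $\{h'_i\}$ to $\{t_i\}$. The arcs $h_ih'_j$ join them in the required pairing. ∎

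## 7. Proof of Corollary 3

For the lower bound, orient all edges incident with a maximum independent set away from it. Every Hamilton cycle then enters each vertex of that set along a backward edge.

For the upper bound, let $a=\alpha(G)$ and $k=2\cdot10^8(a+1)^2+2$.

**Step 1.** *A $k$-strong digraph with $\alpha\le a$ has a Hamilton path from any vertex $x$ to any other vertex $y$.*

Replace $x$ and $y$ by one new vertex with the remaining out-neighbours of $x$ and the remaining in-neighbours of $y$. The result is $(k-2)$-strong and has independence number at most $a+1$. Now apply Theorem 1.

**Step 2.** *There is $h=h(a)$ with the following property. If $H$ is a $k$-connected graph with $\alpha(H)\le a$, then every orientation $D$ of $H$ becomes $k$-strong after adding the reverses of at most $h$ arcs.*

Call a nonempty set $X$ a *trap* if it has fewer than $k$ out-neighbours outside $X$. An inclusion-minimal trap induces a strongly connected subdigraph, because a terminal strong component of a trap is a trap.

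Take a maximal family $X_1,\dots,X_r$ of disjoint minimal traps, and pick $x_i\in X_i$. The $x_i$ span at most $r(k-1)$ arcs, so $r\le2ak$ by (2). Let $S^+$ consist of each $x_i$ and the out-neighbours of each $X_i$ outside $X_i$. Then $|S^+|\le2ak^2$.

Every minimal trap meets some $X_i$. It either equals $X_i$ or, being strongly connected, contains an out-neighbour of $X_i$ outside $X_i$. Thus $S^+$ meets every trap. Define $S^-$ in the same way for the reverse of $D$.

Join every two vertices of $S^+\cup S^-$ by $k$ internally disjoint paths in $H$. We may take their interiors to be induced paths, each with at most $2a$ vertices. Add the reverse of every arc on these paths. The number of added arcs is bounded in terms of $a$.

Let $|Z|<k$ and $u,v\notin Z$. The set reachable from $u$ in $D-Z$ is a trap, so $u$ reaches a vertex of $S^+$. Similarly, a vertex of $S^-$ reaches $v$ in $D-Z$. These two vertices are equal or are joined by a doubled path avoiding $Z$. This proves Step 2.

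By Steps 1 and 2, every orientation of such a graph $H$ has a Hamilton path between any two prescribed vertices with at most $h$ backward edges.

**Step 3.** Start with $Z=\varnothing$. While some component $H$ of $G-Z$ is not $(k+2a|Z|)$-connected, do the following. If $H$ has at most $k+2a|Z|$ vertices, add all of it to $Z$. Otherwise add a separating set of $H$ of size less than $k+2a|Z|$.

The components removed whole and the current components are pairwise non-adjacent, so together they number at most $a$. Each separation increases this total. The process therefore stops within $2a$ steps, and $|Z|$ is bounded in terms of $a$.

Fix an orientation of $G$. If $Z=\varnothing$, apply Steps 1 and 2 to the ends of an edge. This gives a Hamilton cycle with at most $h+1$ backward edges.

Otherwise take a Hamilton cycle of $G$ with a direction of traversal. Deleting $Z$ cuts it into at most $|Z|$ segments. Each component $H$ of $G-Z$ has more than $|Z|$ vertices, so it contains a segment with distinct ends. Fix one such segment in each $H$.

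Replace every other segment by a shortest path between its ends within its own vertex set. Each replacement has at most $2a$ vertices, so $H$ minus these replacements is still $k$-connected. Replace the fixed segment by a Hamilton path of this remaining graph that has the same ends and at most $h$ backward edges.

The result is a Hamilton cycle of $G$ with at most $ah+(2a+2)|Z|$ backward edges. ∎
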